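\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\dhat}{\hat d}

\title[Stability of the Ehlers--Geren--Sachs theorem]{Stability of the Ehlers--Geren--Sachs theorem and applications to null distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an almost isotropic universe is close to a Friedmann--Lema\^itre--Robertson--Walker spacetime. We consider expanding solutions of the Einstein equations with smooth cosmological time and matter obeying standard energy conditions. If the background radiation is almost isotropic in mean square and the universe expands by a large factor, then the metric is uniformly close to an FLRW metric and the null distances are almost isometric. Apart from a volume and a diameter bound on one slice, we assume no bound on the curvature, the shear, the density or any derivative of the temperature, and no symmetry. The proof rests on harmonic charts whose size is controlled by the Raychaudhuri equation alone.
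\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A Friedmann--Lema\^itre--Robertson--Walker (FLRW) spacetime is a warped product, $-d\tau^2+a(\tau)^2h_0$, whose three dimensional fiber has constant sectional curvature. The classical justification for modelling the universe in this way is the theorem of Ehlers, Geren and Sachs \cite{EGS}: if all the freely falling observers of an expanding universe see exactly isotropic collisionless radiation, and the matter is suitable, then the spacetime is FLRW. Real radiation is only almost isotropic, so the theorem is useful only if it is stable.

Sakovich and Sormani \cite{SS24} open their paper on distances between spacetimes by asking in what sense an almost isotropic universe is close to an FLRW spacetime. They propose to measure closeness using the cosmological time of Andersson, Galloway and Howard \cite{AGH} and the null distance of Sormani and Vega \cite{SV}. Meco, Sakovich and Sormani \cite{MSS} laid foundations for this program by proving, with the help of uniform Temple charts, that the resulting metric spaces are rectifiable and, together with their time functions, determine the spacetime. In this article we answer the question for the following class of spacetimes. A cosmological constant $\Lambda\in\R$ is fixed throughout.

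\begin{defn}\label{def:universe}
A \emph{universe of age $T\in[3,\infty)$} is a smooth spacetime
\[
N=(0,T)\times\Sigma,\qquad g=-d\tau^2+h_\tau,
\]
where $\Sigma$ is a connected $3$-manifold and the metrics $h_\tau$ are complete, whose stress-energy tensor $\T=\Ric-\frac12Rg+\Lambda g$ satisfies the dominant energy condition and has nonnegative mean pressure $p=\frac13\tr_{h_\tau}\T$.
\end{defn}

Here $\tau$ is the cosmological time and the observers $u=\partial_\tau$ fall freely. The matter may be any mixture of dust, radiation, collisionless gas and electromagnetic fields. The tangent of a future null geodesic has the form $E(u+n)$, where $E>0$ and $n$ is a unit vector orthogonal to $u$. A \emph{temperature field} is a smooth function $\Theta(x,n)>0$ such that $\Theta/E$ is constant along each null geodesic. For a gas of free photons, $\Theta$ is the fourth root of the intensity. Its \emph{anisotropy} at $x\in N$ is the variance of $\log\Theta$ over the sky,
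\[
\mathcal A(x)=\fint_{S^2}\Big|\log\Theta(x,n)-\fint_{S^2}\log\Theta(x,\cdot)\Big|^2dn.
\]
Our main result is the following theorem, in which $V(\tau)=\Vol(\Sigma,h_\tau)$.

\begin{thm}\label{thm:main}
Given $D,v>0$ and $\epsilon\in(0,\frac14)$ there is $Z>1$, and for every $T$ there is $\delta>0$, with the following property. Let $(N,g)$ be a universe of age $T$ such that
\begin{enumerate}
\item $\diam(\Sigma,h_1)\le D$ and $V(1)\ge v$;
\item the scale factor $a(\tau)=(V(\tau)/V(1))^{1/3}$ is nondecreasing and $\sup a\ge Z$;
\item there is a temperature field with $\int_0^T\fint_\Sigma\mathcal A\,dV_{h_\tau}\,d\tau\le\delta$.
\end{enumerate}
Then $\Sigma$ carries a metric $h_0$ of constant curvature, and there is a time preserving $C^1$ diffeomorphism $F$ of $[\epsilon,T-\epsilon]\times\Sigma$ such that
\begin{equation}\label{eq:close}
|F^*g-g_0|\le\epsilon\ \text{ at every point},\qquad g_0=-d\tau^2+a(\tau)^2h_0 .
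\end{equation}
The norm is that of the Riemannian metric $g_0+2d\tau^2$.
\end{thm}

The conclusion controls the distances of \cite{SS24} between the cosmic strips $N_{s,t}=\tau^{-1}(s,t)$.

\begin{cor}\label{cor:null}
In Theorem \ref{thm:main}, let $\epsilon\le s<t\le T-\epsilon$ and let $\dhat$ and $\dhat_0$ be the null distances of $(N_{s,t},g)$ and $(N_{s,t},g_0)$. Then
\[
(1-2\epsilon)\,\dhat_0\le F^*\dhat\le(1+2\epsilon)\,\dhat_0 .
\]
In particular, the intrinsic timed-Hausdorff distance between the two strips is at most $2\epsilon\diam(N_{s,t},\dhat_0)$.
\end{cor}

An approximate version of \cite{EGS} was derived by Stoeger, Maartens and Ellis \cite{SME}. They work to first order in the anisotropy, and they assume that derivatives of the multipoles of the radiation are small as well. This additional hypothesis is not directly observable, and its role has long been debated; see R\"as\"anen \cite{Ras} and Clarkson and Maartens \cite{CM}. Nilsson, Uggla, Wainwright and Lim \cite{NUWL} showed that without it the Weyl curvature need not be small, so closeness in $C^2$ cannot be expected. Lee, Nungesser and Stalker \cite{LNS} studied spatially homogeneous solutions, and Sormani \cite{Sor} proved a Gromov--Hausdorff stability theorem for almost isotropic Riemannian manifolds. To our knowledge, Theorem \ref{thm:main} is the first stability theorem for \cite{EGS} that needs neither symmetry nor a hypothesis on derivatives.

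The large expansion factor $Z$ cannot be omitted. Its role is explained by the next theorem, which also covers noncompact slices. We call a sequence of universes $(N_j,g_j)$ of a common age $T$, with base points $y_j\in\Sigma_j$, \emph{noncollapsed} if the volumes of the balls $B_{h_1}(y_j,1)$ have a positive lower bound. We put
\[
\Omega_j(l)=[1/l,T-1/l]\times\bar B_{h_1}(y_j,l),\qquad l\ge1.
\]
We say that the sequence \emph{converges} to $(N,g)$ if there are time preserving $C^1$ embeddings $F_j$ of an exhaustion of $N$ into $N_j$ such that $F_j^*g_j\to g$ locally uniformly, and such that for each $l$ the set $\Omega_j(l)$ eventually lies in the image of a fixed compact set.

\begin{thm}\label{thm:limit}
Suppose that a noncollapsed sequence of universes has temperature fields with $\int_{\Omega_j(l)}\mathcal A_j\to0$ for every $l$. Then a subsequence converges to a warped product
\begin{equation}\label{eq:warped}
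g=-d\tau^2+a(\tau)^2\bar h,\qquad a\in C^{1,1}_{\rm loc}(0,T),\quad a(1)=1,
\end{equation}
where $\bar h$ is complete and has bounded weak Ricci curvature. If $a$ is nondecreasing, then for each $\tau\ge1$ there is a constant $\kappa$ such that
\begin{equation}\label{eq:pinch}
|\Ric(\bar h)-2\kappa\bar h|_{\bar h}\le C(\Lambda)/a(\tau).
\end{equation}
\end{thm}

The rate in \eqref{eq:pinch} is optimal, see Example \ref{ex:sharp}. For the matter of the standard cosmological model we obtain more: the dust becomes homogeneous in the weak sense, and the Friedmann equation holds.

\begin{thm}\label{thm:friedmann}
In Theorem \ref{thm:limit}, suppose that $\T_j=\varrho_j\,d\tau^2+P_j$, where $\varrho_j\ge0$, $\dv(\varrho_ju_j)=0$, and $P_j$ is trace free and satisfies the dominant energy condition. If $a$ is not constant, there are constants $\kappa$, $M\ge0$ and $0\le Q\le C(\Lambda)$ such that $\varrho_j\rightharpoonup Ma^{-3}$ and
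\[
3\frac{\dot a^2}{a^2}=\Lambda-\frac{3\kappa}{a^2}+\frac M{a^3}+\frac Q{a^4},
\qquad |\Ric(\bar h)-2\kappa\bar h|_{\bar h}\le\frac{CQ}{\sup a^2}.
\]
\end{thm}

For dust, one may instead measure isotropy by the shear $\sigma$ of the observers, which is the anisotropy of their Hubble law. No condition on the expansion is then needed.

\begin{thm}\label{thm:shear}
Suppose that a noncollapsed sequence of universes has $\T_j=\rho_j\,d\tau^2$ and $\int_{\Omega_j(l)}|\sigma_j|^2\to0$ for every $l$. Then a subsequence converges to a smooth FLRW dust solution with cosmological constant $\Lambda$.
\end{thm}

To compare different spacetimes we need charts whose size does not depend on the curvature, whereas the size of the Temple charts in \cite{MSS} does. In Section \ref{sec:prelim} we use the Raychaudhuri equation to control the Ricci curvature of the Riemannianized metric $g+2d\tau^2$ in a weak norm which improves on small scales. In Section \ref{sec:charts} we construct harmonic charts of uniform size, and prove that \emph{every} noncollapsed sequence of universes has a convergent subsequence whose limit satisfies the same energy conditions, see Theorem \ref{thm:compact} and Proposition \ref{prop:defect}. In Section \ref{sec:app} we apply these charts to prove the results above.

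We point out two limitations. As in \cite{EGS,SME}, the flow of the observers is assumed to be smooth, so caustics and gravitational collapse before time $T$ are not covered; our observers are moreover irrotational. Also, $Z$ and $\delta$ are found by compactness and are not explicit.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

On a universe we write
\[
h=g+d\tau^2,\qquad \gamma=g+2d\tau^2,\qquad K=\tfrac12\mathcal L_ug=\tfrac13Hh+\sigma,\qquad H=\tr_hK.
\]
Norms, balls and distances in $N$ refer to the Riemannian metric $\gamma$, which has the same volume form as $g$. We have $\nabla^\gamma d\tau=K$ and $\Delta_\gamma\tau=\dv u=H$. The density is $\rho=\T(u,u)$, and the spatial part of $\T$ is $ph+\pi$ with $\pi$ trace free. The dominant energy condition states that $\T(X,Y)\ge0$ for future causal $X,Y$. It implies $|\T|\le4\rho$.

Euclidean balls in $\R^4$ are denoted by $B(z,r)$, and $B(r)=B(0,r)$. Constants $C$ may change from line to line, and we pass to subsequences without relabeling.

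\subsection{Estimates along the worldlines}

Let $e=|K|^2+|\Ric(g)|$.

\begin{lem}\label{lem:ray}
In every universe,
\begin{equation}\label{eq:H}
-\sqrt{6|\Lambda|}-\frac6{T-\tau}\le H\le\sqrt{6|\Lambda|}+\frac6\tau .
\end{equation}
If $J\subset[s,T-s]$ is an interval of length at most one, then for all $y\in\Sigma$ and $t,t'\in J$,
\begin{equation}\label{eq:line}
\int_Je(\tau,y)\,d\tau\le C(\Lambda,s),\qquad h_{t'}\le C(\Lambda,s)\,h_t .
\end{equation}
\end{lem}

\begin{proof}
The Raychaudhuri equation reads
\begin{equation}\label{eq:ray}
\partial_\tau H=-|K|^2-\tfrac12(\rho+3p)+\Lambda .
\end{equation}
Hence $\partial_\tau H\le-H^2/6$ whenever $H^2\ge6|\Lambda|$. If \eqref{eq:H} failed, $H$ would blow up inside $(0,T)$, to the past or to the future. Integrating \eqref{eq:ray} now bounds $\int_J(|K|^2+\rho)\,d\tau$, since $p\ge0$. This gives \eqref{eq:line}, because $|\Ric(g)|\le C(\rho+|\Lambda|)$ and $\partial_\tau h=2K$.
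\end{proof}

\begin{lem}\label{lem:wick}
We have $\Ric(\gamma)=\Ric(g)-2\dv_\gamma(u\otimes K)$, where the divergence is taken in the first factor.
\end{lem}

\begin{proof}
For both metrics $\pm d\tau^2+h_\tau$, the normal component of the Ricci tensor is $-\partial_\tau H-|K|^2$ and the mixed component is $\dv_hK-dH$. The spatial component is $\Ric(h_\tau)\mp(\nabla_u^\gamma K+HK)$. Finally, $\nabla^\gamma_uK+HK=\dv_\gamma(u\otimes K)$.
\end{proof}

\subsection{Weak Ricci curvature}

Let $g$ be a metric of any signature which is locally of class $C^0\cap W^{1,2}$. For compactly supported vector fields $X,Y$ of the same class we set
\begin{equation}\label{eq:weak}
\langle\Ric(g);X,Y\rangle=\int\big(\nabla_aX^a\,\nabla_bY^b-\nabla_aX^b\,\nabla_bY^a\big)\,d{\rm vol}_g .
\end{equation}
For smooth $g$ this equals $\int\Ric(X,Y)\,d{\rm vol}_g$. The expression is invariant under coordinate changes of class $C^1\cap W^{2,2}$, and it is continuous under strong convergence of $g$ in $C^0\cap W^{1,2}$. When it is represented by a tensor valued measure, we define $\T$, $\rho$, $p$ and $\pi$ by the usual algebraic formulas. Functions are identified with measures by means of $d{\rm vol}_g$.

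\section{Uniform Harmonic Charts}\label{sec:charts}

We use the blow-up method of Anderson \cite{And}. As in Petersen, Wei and Ye \cite{PWY}, our charts are at first only immersions. A small absolute constant $\epsilon_0\in(0,\frac1{100})$ will be fixed in Lemma \ref{lem:morrey}.

\begin{defn}
An \emph{$r$-chart} at $q\in N$ is a local diffeomorphism $\phi:B(r)\to N$ with $\phi(0)=q$ such that $|\phi^*\gamma-\delta_{\R^4}|\le\epsilon_0$ and the coordinate functions are harmonic for $\phi^*\gamma$.
\end{defn}

We will often use path lifting: a path starting at $\phi(z)$ of length less than $0.9\,(r-|z|)$ has a unique lift starting at $z$.

\subsection{Estimates within a chart}

Let $s\le1$, and consider an $r$-chart at a point with $\tau\in[s,T-s]$, where $r\le s/4$. Pull everything back by the chart. The function $W=\int_{\tau_0}^\tau e\,d\tau$, with $\tau_0$ the time of the center, is bounded by \eqref{eq:line}, and $e=\dv(Wu)-WH$. Testing this identity with a cutoff function shows that $\int_{B(z,t)}e\le Ct^3$ whenever $B(z,2t)\subset B(r)$.

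Now rescale lengths, time and coordinates by $1/r$. We obtain a metric $\gamma$ on $B(1)$ with
\begin{equation}\label{eq:lambda}
|H|\le\lambda,\qquad\int_{B(z,t)}e\le\lambda t^3\quad\text{if }B(z,2t)\subset B(1),\qquad\lambda=C(\Lambda,s)\,r .
\end{equation}
In harmonic coordinates $\Delta_\gamma\gamma_{ab}=-2\Ric(\gamma)_{ab}+Q_{ab}$, where $Q$ is quadratic in $\partial\gamma$. By Lemma \ref{lem:wick},
\begin{equation}\label{eq:system}
\partial_c\big(\sqrt{\det\gamma}\,\gamma^{cd}\partial_d\gamma_{ab}\big)=\sqrt{\det\gamma}\,Q_{ab}+\partial_cA^c_{ab}+G_{ab},
\end{equation}
where $|A|\le C|K|$ and $|G|\le C(e+|K||\partial\gamma|)$ with absolute constants.

\begin{lem}\label{lem:morrey}
If $\epsilon_0$ is small enough, then for $z\in B(\frac12)$ and $t\le\frac18$,
\begin{equation}\label{eq:morrey}
\int_{B(z,t)}|\partial\gamma|^2\le C(1+\lambda)\,t^3 .
\end{equation}
Consequently, on compact subsets of $B(\frac12)$, the tensors $\gamma$, $d\tau$ and $g$ are bounded in $C^{0,1/2}\cap W^{1,2}$ in terms of $\lambda$.
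\end{lem}

\begin{proof}
Let $\mathcal E(t)$ be the left side of \eqref{eq:morrey}. Test \eqref{eq:system} with $\zeta^2(\gamma_{ab}-\delta_{ab})$, where $\zeta$ is a cutoff supported in $B(z,\frac14)$. The quadratic term carries a factor $\epsilon_0$ and can be absorbed, so $\mathcal E(\frac18)\le C(1+\lambda)$.

Next let $\gamma'$ be the Euclidean harmonic extension of $\gamma|_{\partial B(z,t)}$. The maximum principle gives $|\gamma-\gamma'|\le C\epsilon_0$. Testing \eqref{eq:system} with $\gamma-\gamma'$ yields
\[
\int_{B(z,t)}|\partial(\gamma-\gamma')|^2\le C\epsilon_0\,\mathcal E(t)+C\lambda t^3 .
\]
Since $|\partial\gamma'|^2$ is subharmonic and has integral at most $\mathcal E(t)$, we get for $\theta\in(0,\frac12)$
\[
\mathcal E(\theta t)\le C(\theta^4+\epsilon_0)\,\mathcal E(t)+C\lambda t^3 .
\]
Choose $\theta$ and then $\epsilon_0$ so that $C(\theta^4+\epsilon_0)\le\theta^3/2$. Iteration gives \eqref{eq:morrey}, and Morrey's lemma bounds $\gamma$ in $C^{0,1/2}$.

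As $|d\tau|=1$ and $\Delta_\gamma\tau=H$, the Schauder estimate for equations in divergence form bounds $d\tau$ in $C^{0,1/2}$. Finally, $|\partial^2\tau|\le C(|K|+|\partial\gamma|)$.
\end{proof}

\begin{lem}\label{lem:flat}
Given a sequence of rescaled charts with $\lambda_j\to0$, a subsequence of $\gamma_j$ converges on $B(\frac12)$ to a smooth flat metric, in $C^{0,\alpha}_{\rm loc}$ for every $\alpha<\frac12$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:morrey} we may assume that $\gamma_j\to\gamma$ and $d\tau_j\to d\tau$ in $C^{0,\alpha}_{\rm loc}$ and weakly in $W^{1,2}_{\rm loc}$. In \eqref{eq:system} we have, locally, $A_j\to0$ in $L^2$ and $G_j\to0$ in $L^1$, while $Q_j$ is bounded in $L^1$. Test the equation with $\zeta^2(\gamma_j-\gamma)$, which tends to zero uniformly. This shows that $\gamma_j\to\gamma$ strongly in $W^{1,2}_{\rm loc}$.

Hence the coordinates are harmonic for $\gamma$ and $\Delta_\gamma\gamma_{ab}=Q_{ab}(\gamma,\partial\gamma)$. H\"older continuous $W^{1,2}$ solutions of such a system are smooth \cite[Chapter VI]{Gia}, so $\gamma$ is Ricci flat. Since $K_j\to0$, the unit form $d\tau$ is parallel. Thus $\gamma$ is locally the product of a line and a Ricci flat $3$-manifold, and is flat.
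\end{proof}

\subsection{Construction of uniform harmonic charts}

\begin{prop}\label{prop:radius}
For $s\in(0,1]$ there is $r_0=r_0(\Lambda,s)\in(0,s/4]$ such that, in every universe, there is an $r_0$-chart at each point with $\tau\in[s,T-s]$.
\end{prop}

\begin{proof}
Let $r(q)$ be the supremum of the radii $r\le1$ of the charts at $q$. It has a positive lower bound on each compact set. Suppose that $r(p_j)\to0$ for points $p_j$ as in the statement, in a sequence of universes, and put $L_j=r(p_j)^{-1/2}$. Start from $q=p_j$. Whenever some $q'$ within distance $L_jr(q)$ of $q$ has $r(q')<r(q)/2$, replace $q$ by $q'$. The total displacement is at most $2r(p_j)^{1/2}$, so the process stays in a compact set and stops at a point $q_j$.

Rescale so that $r(q_j)=1$. Call a sequence of points \emph{bounded} if its distance to $q_j$ stays bounded. For large $j$ the points of a bounded sequence have $\frac13$-charts, and Lemma \ref{lem:flat} applies to these charts. We will glue them to a large chart.

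Consider open boxes $P=\prod_{i=1}^4(-l_i,l_i)$. By an \emph{almost isometry} on $P$ we mean a sequence of smooth immersions $\psi_j$ into $N_j$, defined on any given compact subset of $P$ for large $j$, such that $\psi_j^*\gamma_j\to\delta_{\R^4}$ in $C^{0,\alpha}_{\rm loc}$ for all $\alpha<\frac12$. Call $P$ \emph{admissible} if every bounded sequence of points with orthonormal frames has, after passing to a subsequence, an almost isometry on $P$ which maps $0$ to these points and whose differentials at $0$ are asymptotic to these frames. A small cube is admissible: compose the $\frac13$-charts with normal coordinates of their flat limit.

We claim that an admissible box stays admissible when one $l_i$ is multiplied by $\frac32$. Let $\psi_j$ be an almost isometry on $P$ and let $z=\frac12l_ie_i$. By admissibility there is an almost isometry $\psi_j'$ on $P+z$ with $\psi_j'(z)=\psi_j(z)$ and with asymptotically the same differential at $z$. Lifting the segments from $z$ gives maps $\Phi_j$ with $\psi_j=\psi_j'\circ\Phi_j$ and $\Phi_j(z)=z$.

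The $\Phi_j$ are local isometries between uniformly H\"older metrics. They pull harmonic coordinates back to harmonic functions, so they are locally bounded in $C^{1,\alpha}$ for every $\alpha<\frac12$. Any limit is a Euclidean isometry which fixes $z$ to first order, and is thus the identity. It follows that the lifts continue over every compact subset of the convex set $P\cap(P+z)$, and that $\Phi_j\to{\rm id}$ there in $C^{1,\alpha}$.

Let $\chi=\chi(x_i)$ be smooth, equal to $1$ for $x_i\le l_i/4$ and to $0$ for $x_i\ge l_i/2$. Then $\psi'_j\circ(\chi\Phi_j+(1-\chi)\,{\rm id})$ joins $\psi_j$ to $\psi_j'$, and gives an almost isometry on $P\cup(P+z)$ which is unchanged near $0$. Doing the same with $-z$ proves the claim.

After finitely many steps we have an almost isometry on a box containing $B(5)$, with $\psi_j(0)=q_j$. Let $x_j^a$ be the $\psi_j^*\gamma_j$-harmonic functions on $B(4)$ with boundary values $x^a$. By the Schauder estimate $x_j^a\to x^a$ in $C^1$. After a translation they define a $2$-chart at $q_j$, which contradicts $r(q_j)=1$.
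\end{proof}

\begin{lem}\label{lem:inj}
Let $\phi$ be an $r_0$-chart at $q$ as in Proposition \ref{prop:radius}.
\begin{enumerate}
\item For $t'\le t\le r_0/10$ we have $\Vol B_\gamma(q,t)\le C(t/t')^4\Vol B_\gamma(q,2t')$.
\item If $\Vol B_\gamma(q,r_0/10)\ge v'>0$, then $\phi$ is injective on $B(r_1)$, where $r_1=r_1(\Lambda,s,v')>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k$ be the number of preimages of $q$ in $B(4t')$. By path lifting, each point of $B_\gamma(q,t)$ has at least $k$ preimages in $B(6t)$, and each point of $N$ has at most $k$ preimages in $B(t')$. Therefore
\[
k\Vol B_\gamma(q,t)\le Ct^4,\qquad t'^4\le Ck\Vol B_\gamma(q,2t').
\]
This proves (1). With $t=t'=r_0/10$ it also bounds the multiplicity of $\phi$ on $B(r_0/10)$ in terms of $v'$.

If (2) fails, there are charts $\phi_j$ and points $z_j\ne z_j'$, both tending to $0$, with $\phi_j(z_j)=\phi_j(z_j')$. Path lifting gives maps $\Phi_j$, defined and injective on a fixed ball about $0$, with $\phi_j\circ\Phi_j=\phi_j$ and $\Phi_j(z_j)=z_j'$. By uniqueness of lifts, an iterate of $\Phi_j$ which has a fixed point near $0$ is the identity. The points $\Phi_j^i(z_j)$ have a common image, and tend to $0$ for each $i$. So the multiplicity bound lets us assume that $\Phi_j^m={\rm id}$ on a fixed ball, for a fixed $m$.

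The components of $\Phi_j$ are harmonic, so we may assume $\Phi_j\to\Phi$ in $C^1$. Then $\Phi(0)=0$, and $S=d\Phi(0)$ satisfies $S^m={\rm id}$. The maps
\[
\Psi_j=\frac1m\sum_{i=0}^{m-1}S^{-i}\Phi_j^i
\]
satisfy $\Psi_j\circ\Phi_j=S\Psi_j$, and converge in $C^1$ to a map which fixes $0$ to first order. Hence $\Psi_j$ has a unique zero in a fixed small ball, and this zero tends to $0$. It is a fixed point of $\Phi_j$, so $\Phi_j={\rm id}$, a contradiction.
\end{proof}

\subsection{Limits of universes}

\begin{thm}\label{thm:compact}
Every noncollapsed sequence of universes has a subsequence which converges to a Lorentzian manifold $(N,g)$ with a time function $\tau$ such that $g(\nabla\tau,\nabla\tau)=-1$. Moreover:
\begin{enumerate}
\item $N$ is covered by limits of injective harmonic charts, with transition maps of class $C^{1,1/2}\cap W^{2,2}$. In these charts $g_j\to g$ and $d\tau_j\to d\tau$, uniformly and weakly in $W^{1,2}$, and the limits are of class $C^{0,1/2}$.
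\item The level set $\Sigma=\{\tau=1\}$ is connected and complete. There is a locally bi-Lipschitz homeomorphism $\Xi:(0,T)\times\Sigma\to N$ with $\Xi(1,y)=y$, $\tau(\Xi(t,y))=t$ and $\partial_t\Xi=u\circ\Xi$, where $u=-\nabla^g\tau$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $l$. By \eqref{eq:line}, the volume of $\Omega_j(l)$ is bounded below, and any two of its points are joined within it by a path of bounded length. Lemma \ref{lem:inj}(1) gives volume doubling at small radii. By the usual chaining argument, $\Omega_j(l)$ is covered by a bounded number of balls of radius $r_0/10$, and all such balls centered in $\Omega_j(l)$ have comparable volumes. So these volumes are bounded below.

By Lemmas \ref{lem:morrey} and \ref{lem:inj}(2), $\Omega_j(l)$ is covered by a bounded number of injective harmonic charts of a fixed radius, in which $\gamma_j$ and $d\tau_j$ are bounded in $C^{0,1/2}\cap W^{1,2}$. The components of the transition maps are harmonic. They are therefore bounded in $C^{1,1/2}$, and also in $W^{2,2}$, by the transformation law of the Christoffel symbols.

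The Cheeger--Gromov construction \cite[Section 11.3]{Pet} and a diagonal argument in $l$ give a connected limit satisfying (1), together with embeddings $F_j$ such that $F_j^*\gamma_j\to\gamma$ in $C^0_{\rm loc}$ and $\tau_j\circ F_j\to\tau$ in $C^1_{\rm loc}$. To make $F_j$ time preserving, move points along a fixed smooth vector field transverse to the levels of $\tau$. By the implicit function theorem this correction tends to the identity in $C^1_{\rm loc}$.

By \eqref{eq:line} the flows of $u_j$ are locally uniformly bi-Lipschitz. Since $u_j\to u$ uniformly in the charts, the Arzel\`a--Ascoli theorem yields $\Xi$. Then $\Sigma$ is connected because $N$ is, and it is complete because it is the pointed limit of the complete slices $\{\tau_j=1\}$.
\end{proof}

We define $h,\gamma,K,H$ and $\sigma$ on the limit as before. In the charts, $K_j\rightharpoonup K$ weakly in $L^2$, and $H$ satisfies \eqref{eq:H}.

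\subsection{The Einstein equations in the limit}

Since $\partial g_j$ converges only weakly, the limit may contain additional energy in the form of gravitational radiation. This effect was studied by Burnett \cite{Bur}, and Green and Wald \cite{GW} showed, assuming pointwise bounds on $\partial g_j$, that the additional term is trace free and has positive energy. We need a version without these bounds. Like Huneau and Luk \cite{HL}, we use microlocal defect measures.

We recall the theorem of Tartar \cite[Section 1]{Tar}, see also G\'erard \cite{Ger}. If $U_j\rightharpoonup0$ in $L^2_{\rm loc}(\Omega;\R^k)$ with $\Omega\subset\R^4$, then along a subsequence there is a measure $\mathsf m$ on $\Omega\times S^3$, with values in the nonnegative Hermitian matrices, such that:
\begin{itemize}
\item[(a)] $\int\langle B U_j,U_j\rangle\,dx\to\int\tr(B\,d\mathsf m)$ for every continuous compactly supported matrix $B=B(x)$;
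\item[(b)] if $B^a=B^a(x)$ are continuous and $\partial_a(B^aU_j)\to0$ in $H^{-1}_{\rm loc}$, then $\xi_aB^a(x)\,\mathsf m=0$, where $\xi\in S^3$.
\end{itemize}

\begin{prop}\label{prop:defect}
In Theorem \ref{thm:compact} we may assume that $\T_j$ converges weakly as a measure, and then
\[
\T=\lim\T_j+\W,\qquad \W=\int\xi\otimes\xi\,d\nu,
\]
where, in each chart, $\nu$ is a nonnegative measure on the null covectors. In particular, $\T$ is a measure which satisfies the dominant energy condition and has $p\ge0$. If $\sigma_j\to0$ in $L^2_{\rm loc}$, then $\W=0$.
\end{prop}

\begin{proof}
We work in a chart, raise indices with $g$, and let $w_j=g_j-g$. Let $\mathsf m$ be a defect measure of $U_j=(\partial w_j,\partial(u_j-u))$. Up to an error tending to zero in $L^2$, the difference $\Gamma_j-\Gamma$ of the Christoffel symbols equals
\[
(\Gamma'_j)^a_{bc}=\tfrac12g^{ad}\big(\partial_b(w_j)_{dc}+\partial_c(w_j)_{db}-\partial_d(w_j)_{bc}\big).
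\]

By \eqref{eq:lambda} and \eqref{eq:morrey}, both $|\Ric(g_j)|$ and $|\Gamma_j|^2$ have integral at most $Ct^3$ on balls of radius $t$. A family of functions with this property is precompact in $H^{-1}_{\rm loc}$. Indeed, after a cutoff, the Littlewood--Paley piece of frequency $2^k$ is bounded by $C2^k$ in $L^\infty$ and by $C$ in $L^1$, so the family is bounded in $H^{-3/4}$. The coordinate formula for the Ricci tensor therefore gives
\begin{equation}\label{eq:H-1}
\partial_a(\Gamma_j')^a_{bc}-\partial_b(\Gamma_j')^a_{ac}\to0\quad\text{in }H^{-1}_{\rm loc}.
\end{equation}

Since $U_j$ is a gradient, (b) shows that the range of $\mathsf m$ at $(x,\xi)$ consists of vectors $(\xi\otimes w,\xi\otimes u')$, with $w$ a symmetric tensor. By \eqref{eq:H-1}, they satisfy
\begin{equation}\label{eq:symbol}
g(\xi,\xi)\,w=\xi\otimes\eta+\eta\otimes\xi,\qquad\eta=w\xi-\tfrac12(\tr w)\,\xi .
\end{equation}
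Treating real and imaginary parts separately, we may take $w$ real. By \eqref{eq:weak} and (a), the difference $\lim\Ric(g_j)-\Ric(g)$ is a superposition, with nonnegative weights, of the tensors
\[
q_{bd}=\Gamma'^a_{ab}\Gamma'^c_{cd}-\Gamma'^c_{ab}\Gamma'^a_{cd},
\qquad\Gamma'^a_{bc}=\tfrac12(\xi_bw^a_c+\xi_cw^a_b-\xi^aw_{bc}).
\]

If $\xi$ is not null, \eqref{eq:symbol} gives $\Gamma'^a_{bc}=\xi_b\xi_c\eta^a/g(\xi,\xi)$, and so $q=0$. If $\xi$ is null, then $\eta=0$ and a direct computation gives
\[
q=-\tfrac14\big(w^{ab}w_{ab}-\tfrac12(\tr w)^2\big)\,\xi\otimes\xi .
\]
The bracket does not change if $w$ is replaced by $w-\frac12(\tr w)g$, which annihilates $\xi$. It therefore equals $|\hat w|^2$, where $\hat w$ is the trace free part of the restriction of $w$ to the spacelike plane orthogonal to $u$ and $\xi$. Thus $\W=\Ric(g)-\lim\Ric(g_j)$ has the stated form. As it is trace free, it also equals $\T-\lim\T_j$. The energy conditions hold for $\xi\otimes\xi$ and are preserved by sums and weak limits.

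Finally, the symbol of $2(K_j-K)$ is $\xi(u)w+\xi\otimes u'+u'\otimes\xi$. If $\sigma_j\to0$ strongly, (a) shows that the spatial trace free part of this symbol vanishes on the range of $\mathsf m$. For null $\xi$ we restrict to the plane above and obtain $\xi(u)\hat w=0$. Hence $\hat w=0$ and $\W=0$.
\end{proof}

\section{Applications of Uniform Harmonic Charts}\label{sec:app}

Throughout this section $(N,g)$ is a limit as in Theorem \ref{thm:compact} and Proposition \ref{prop:defect}, unless stated otherwise.

\subsection{Isotropic radiation forces isotropic expansion}

The argument of \cite{EGS} takes moments of the transport equation for the radiation. We do the same in weak form. All derivatives then fall on test functions, where our charts control them.

\begin{prop}\label{prop:egs}
Under the assumptions of Theorem \ref{thm:limit}, the limit has $\sigma=0$, and $H$ depends only on $\tau$.
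\end{prop}

\begin{proof}
On a universe, let $\mathcal X$ be the vector field on the bundle of directions $(x,n)$ which generates the null geodesics parametrized by $\tau$. Along such a geodesic,
\[
\frac{d}{d\tau}\log E=-K(n,n),\qquad\frac{Dn}{d\tau}=K(n,n)(u+n)-Kn .
\]
Liouville's theorem for the measure $E^2dE\,dn\,dV_{h_\tau}$ shows that the divergence of $\mathcal X$ with respect to $dn\,d{\rm vol}_g$ is $3K(n,n)$.

Write $\log\Theta=\bar\vartheta+\vartheta'$, where $\bar\vartheta$ is the mean over the sky. Since $\mathcal X\log\Theta=-K(n,n)$, integration by parts gives, for compactly supported $f=f(x,n)$,
\begin{equation}\label{eq:moments}
\int_N\fint_{S^2}\big(d\bar\vartheta(u+n)+K(n,n)\big)f=\int_N\fint_{S^2}\vartheta'\,\big(\mathcal Xf+3K(n,n)f\big).
\end{equation}
We apply this to $g_j$ in one of the charts of Theorem \ref{thm:compact}. Suppose that $f_j$ is a polynomial in $n$ of degree at most two, whose coefficients have a fixed compact support and are bounded in $C^0\cap W^{1,2}$. Then $\mathcal Xf_j+3K_j(n,n)f_j$ is bounded in $L^2$. As $\vartheta_j'\to0$ in $L^2$, both sides of \eqref{eq:moments} tend to zero.

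First let $f_j=B_j(n,n)$, where $B_j$ is the spatial trace free part, with respect to $g_j$, of a fixed smooth compactly supported symmetric tensor $B$. The term with $d\bar\vartheta_j$ has mean zero over the sky, and $\fint K_j(n,n)f_j=\frac2{15}\langle\sigma_j,B\rangle$. Hence $\sigma_j\rightharpoonup0$.

Next, given a smooth compactly supported vector field $X$, let
\[
f_j=|\det g_j|^{-1/2}\big(d\tau_j(X)+3g_j(X,n)\big).
\]
The left side of \eqref{eq:moments} becomes $\int(d\bar\vartheta_j+\frac13H_j\,d\tau_j)(X)\,dx$. So the bounded form $H\,d\tau$ is a distributional limit of exact forms, and is locally the differential of a Lipschitz function. In $C^1$ coordinates having $\tau$ as the first coordinate, this function depends only on $\tau$, and hence so does $H$. The levels of $\tau$ are connected, so this holds globally.
\end{proof}

\subsection{The limit is a warped product}

\begin{prop}\label{prop:warped}
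Suppose that $\sigma=0$ and $H=H(\tau)$, and define $a$ by $3\dot a/a=H$ and $a(1)=1$. Then $N$ is $C^1$ isometric to a warped product \eqref{eq:warped}, where $\bar h$ is the metric induced on $\Sigma$. In harmonic coordinates $\bar h$ is of class $C^{0,1/2}\cap W^{1,2}$, and $\Ric(\bar h)$ is bounded. With $\kappa(\tau)=\frac13\Lambda a^2-\dot a^2$, we have
\begin{align}
\rho+3p&=2\Lambda-6\ddot a/a,\label{eq:F1}\\
\Ric(\bar h)&=\big(2\kappa(\tau)+\tfrac23\rho a^2\big)\bar h+\pi,\label{eq:F2}\\
\partial_\tau(\rho a^3)&=-3pa^2\dot a.\label{eq:F3}
\end{align}
\end{prop}

\begin{proof}
Since $\Xi$ is locally bi-Lipschitz and $u\in W^{1,2}$, the map $\partial_t\Xi=u\circ\Xi$ is of class $W^{1,2}$ and the chain rule applies. Thus, for almost every $y$, the vectors $Y_i=\partial\Xi/\partial y^i$ are absolutely continuous in $t$, with $\partial_tY_i=(\partial u)Y_i$. The coefficients of $\gamma\circ\Xi$ are also absolutely continuous in $t$ for almost every $y$. Therefore
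\[
\partial_t\,\gamma(Y_i,Y_k)=2K(Y_i,Y_k)=2\frac{\dot a}a\,\gamma(Y_i,Y_k).
\]
As $d\tau(Y_i)=0$, we get $\Xi^*\gamma=dt^2+a^2\bar h$ almost everywhere.

To improve the regularity of $\Xi$, take local harmonic coordinates $x^i$ for the H\"older metric $\bar h$ and extend them to be constant along the curves $\Xi(\cdot,y)$. They are Lipschitz, and by the formula just proved they are weakly $\gamma$-harmonic. In the charts of Theorem \ref{thm:compact} they are of class $C^{1,1/2}$ by the Schauder estimate. They are of class $W^{2,2}$ by difference quotients, since $\partial\gamma\in L^2$ and $dx^i$ is bounded. So $(\tau,x)$ is a bi-Lipschitz coordinate system of class $C^1\cap W^{2,2}$, in which $g$ has the form \eqref{eq:warped}.

We may compute \eqref{eq:weak} in these coordinates. Approximating $a$ and $\bar h$ in $C^0\cap W^{1,2}$ shows that the usual formula holds weakly:
\[
\Ric(g)=-3\frac{\ddot a}a\,d\tau^2+\Ric(\bar h)+(a\ddot a+2\dot a^2)\bar h .
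\]
Comparing with $\Ric(g)=\T+(\frac12(\rho-3p)+\Lambda)g$ gives \eqref{eq:F1} and \eqref{eq:F2} as identities of measures.

By \eqref{eq:F1}, $\rho+3p$ is the product of a measure in $\tau$ and the volume of $\bar h$, and by Proposition \ref{prop:defect} we have $|\T|\le4\rho\le4(\rho+3p)$. Averaging \eqref{eq:F2} in $\tau$ shows that $\Ric(\bar h)$ is bounded. The trace of \eqref{eq:F2} reads
\begin{equation}\label{eq:F4}
\rho a^2=\tfrac12R(\bar h)-3\kappa(\tau).
\end{equation}
So $\rho$, and with it $\T$, is a locally bounded function, and $a\in C^{1,1}_{\rm loc}$ by \eqref{eq:F1}. Differentiating \eqref{eq:F4} and using \eqref{eq:F1} gives \eqref{eq:F3}.
\end{proof}

Since $\ddot a/a=\frac13\dot H+\frac19H^2$, the bound \eqref{eq:H} and the identity \eqref{eq:F1} also show that on almost every worldline
\begin{equation}\label{eq:rho}
\int_{1/2}^1\rho\,d\tau\le C(\Lambda),\qquad |\log a|\le C(\Lambda)\ \text{ on }[\tfrac12,1].
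\end{equation}

\subsection{The stability theorems}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The first assertion follows from Theorem \ref{thm:compact} and Propositions \ref{prop:egs} and \ref{prop:warped}. If $\dot a\ge0$, then $\rho a^3$ is nonincreasing by \eqref{eq:F3}. So \eqref{eq:rho} gives $\rho a^3\le C(\Lambda)$ for $\tau\ge1$. The dominant energy condition gives $|\pi|_{\bar h}\le4\rho a^2$, and \eqref{eq:F2} yields \eqref{eq:pinch} with $\kappa=\kappa(\tau)$ for almost every $\tau\ge1$. By continuity it holds for every $\tau\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider universes of a common age $T$ which satisfy (1), (2) and (3) with $\delta=\delta_j\to0$. By Theorem \ref{thm:compact} a subsequence converges, and the limit has compact slices. In particular the volumes $V_j(\tau)$ converge locally uniformly, so Theorem \ref{thm:limit} applies and the scale factors $a_j$ converge locally uniformly to its function $a$. This function is nondecreasing. The upper bound in \eqref{eq:H} gives $a_j(\tau)\ge Ze^{-C(T-\tau)}$ for $\tau\ge1$, so $\sup a\ge Z$.

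Let $\mathcal M_Z$ be the class of all fibers $(\Sigma,\bar h)$ obtained in this way, for all $T$. By \eqref{eq:pinch}, applied at $\tau=1$ and at a time with $a\ge Z/2$, each of them satisfies
\begin{equation}\label{eq:MZ}
|\Ric(\bar h)|\le C(\Lambda),\qquad|\Ric(\bar h)-2\kappa\bar h|\le C(\Lambda)/Z
\end{equation}
for some constant $\kappa$.

We claim that, for $Z$ large enough, every member of $\mathcal M_Z$ is as close as we please in $C^0$ to a metric of constant curvature, after a $C^1$ diffeomorphism. The radii and bounds of the charts around $\{\tau=1\}$ depend only on $\Lambda$, $D$ and $v$. Hence the members of $\mathcal M_Z$ have diameter at most $D$ and have harmonic charts of a uniform radius, in which $\bar h$ is close to the Euclidean metric and bounded in $C^{0,1/2}$. Any sequence $\bar h_i\in\mathcal M_{Z_i}$ with $Z_i\to\infty$ therefore subconverges in $C^{0,\alpha}$. By \eqref{eq:MZ}, the tests used in Lemmas \ref{lem:morrey} and \ref{lem:flat} show that it is bounded, and then that it converges strongly, in $W^{1,2}$. The limit is weakly Einstein, hence smooth, and has constant curvature because the dimension is three. This proves the claim.

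Fix $Z$ so that the error in the claim is at most $\epsilon/10$, and fix $T$. If no $\delta$ had the required property, there would be counterexamples with $\delta_j\to0$. A subsequence converges to $-d\tau^2+a^2\bar h$ with $\bar h\in\mathcal M_Z$. The embeddings $F_j$ map compact slices into connected slices, so they are diffeomorphisms between the strips $\{\epsilon\le\tau\le T-\epsilon\}$. Since $F_j^*g_j\to g$ and $a_j\to a$ uniformly there, \eqref{eq:close} holds for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:friedmann}]
Since $P_j$ and $\W$ are trace free, the weak limit of $\varrho_j$ is $\varrho=-\tr_g\T=\rho-3p$. The equation $\dv(\varrho_ju_j)=0$ passes to the limit, so $\varrho=M(y)a^{-3}$ with $M\ge0$. We have $2\rho=(\rho+3p)+\varrho$. By \eqref{eq:F1} and \eqref{eq:F4}, the quantity
\[
a(\tau)\,R(\bar h)(y)-M(y)
\]
depends only on $\tau$. As $a$ is not constant, both $R(\bar h)=6\kappa$ and $M$ are constant.

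Now $\rho$ depends only on $\tau$, and \eqref{eq:F3} with $3p=\rho-\varrho$ gives $\rho-\varrho=Qa^{-4}$ for a constant $Q\ge0$. It is bounded by \eqref{eq:rho}, and \eqref{eq:F4} becomes the Friedmann equation. The tensor $\T-\varrho\,d\tau^2=\lim P_j+\W$ satisfies the dominant energy condition, has density $Qa^{-4}$, and has spatial trace free part $\pi$. So $|\pi|_{\bar h}\le4Qa^{-2}$ at almost every time. By \eqref{eq:F2}, $\pi=\Ric(\bar h)-2\kappa\bar h$, which proves the last estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shear}]
The limit has $\sigma=0$, and $\T=\rho\,d\tau^2$ by Proposition \ref{prop:defect}. Let $Y\in C^0\cap W^{1,2}$ be compactly supported and orthogonal to $u$. Since $\nabla u=\frac13Hh$ and $g(\nabla_uY,u)=0$, formula \eqref{eq:weak} gives
\[
0=\langle\Ric(g);u,Y\rangle=\tfrac23\int H\dv Y\,d{\rm vol}_g .
\]
In a chart, replace one of the coordinates by $\tau$ and take $Y=\zeta\,|\det g|^{-1/2}\partial_i$, with $\partial_i$ spatial and $\zeta$ a test function. We find $\partial_iH=0$, so Proposition \ref{prop:warped} applies.

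As $p=0$, the density depends only on $\tau$ by \eqref{eq:F1}, and $\rho=Ma^{-3}$ by \eqref{eq:F3}. Hence $a$ is smooth. As $\pi=0$, \eqref{eq:F2} shows that $\bar h$ is weakly Einstein, so it is smooth and has constant curvature.
\end{proof}

\begin{example}\label{ex:sharp}
Let $\Lambda=0$, $Z\ge3$, $T=Z^{3/2}$ and $a=\tau^{2/3}$. Let $\bar h$ be the product of a circle and a closed surface of curvature $-c/Z$, where $c>0$ is a small absolute constant. The metric $-d\tau^2+a^2\bar h$ has
\[
\rho=\frac4{3a^3}-\frac c{Za^2},
\]
no energy flux, and principal pressures $c/(Za^2)$, $0$, $0$. Since $a\le Z$, it is a universe. The temperature field $\Theta=1/a$ is exactly isotropic, but the slices carry no metric of constant curvature, and the trace free Ricci tensor of $\bar h$ has size comparable to $1/Z$. So the expansion hypothesis in Theorem \ref{thm:main} is necessary, and the rate in \eqref{eq:pinch} is optimal.
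\end{example}

\subsection{Null distance}

The null length of a piecewise causal curve is the total variation of $\tau$ along it. The null distance $\dhat$ of Sormani and Vega \cite{SV} is the infimum of the null lengths of the piecewise causal curves joining two points. The cosmological time of a strip $N_{s,t}$ is $\tau-s$, which defines the same null lengths as $\tau$.

\begin{lem}\label{lem:finsler}
For a smooth metric $-d\tau^2+h_\tau$ on $(s,t)\times\Sigma$, the null distance is the length distance of the norm
\[
\|X\|_g=\max\big\{|d\tau(X)|,\ \sqrt{g(X,X)+d\tau(X)^2}\big\}.
\]
\end{lem}

\begin{proof}
On causal vectors $\|X\|_g=|d\tau(X)|$, so $\dhat$ is at least the length distance. Conversely, let $\beta>0$. Every vector $X$ is a sum $X_1+X_2$ with
\[
(1+\beta)|X_i|_h\le|d\tau(X_i)|,\qquad|d\tau(X_1)|+|d\tau(X_2)|\le(1+\beta)\|X\|_g .
\]
In product coordinates, a sufficiently short segment can therefore be replaced by two timelike segments, of total null length at most $1+2\beta$ times its length. Approximating a curve by such segments and letting $\beta\to0$ gives the reverse inequality.
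\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:null}]
Since $F$ preserves $\tau$ and $(g_0+2d\tau^2)(X,X)\le2\|X\|_{g_0}^2$, the estimate \eqref{eq:close} gives
\[
\big|\,\|dF(X)\|_g^2-\|X\|_{g_0}^2\big|\le2\epsilon\,\|X\|_{g_0}^2 .
\]
The first assertion follows from Lemma \ref{lem:finsler}.

The intrinsic timed-Hausdorff distance \cite{SS24} is the infimum, over dense sequences $\{x_i\}$ in the two completed spaces, of the Hausdorff distance in $\ell^\infty$ between their images under the maps $x\mapsto(\tau(x)-s,\dhat(x_1,x),\dhat(x_2,x),\dots)$. Choose any dense sequence in $(N_{s,t},\dhat_0)$, and its image under $F$ in the other space. The images of $x$ and $F(x)$ then differ by at most $2\epsilon\diam(N_{s,t},\dhat_0)$ in every coordinate.
\end{proof}

Two other notions of closeness follow from \eqref{eq:close}. For oriented $\Sigma$, bi-Lipschitz closeness controls the intrinsic flat distance between the strips, by Sormani and Wenger \cite[Section 5]{SW}. Also, the causal relation and the time separation of $F^*g$ lie between those of the two FLRW metrics $-(1\pm\epsilon)d\tau^2+(1\mp\epsilon)a^2h_0$.

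\begin{thebibliography}{99}

\bibitem{And} M.~T. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, \emph{Invent. Math.} 102 (1990), 429--445.

\bibitem{AGH} L. Andersson, G.~J. Galloway and R. Howard, The cosmological time function, \emph{Classical Quantum Gravity} 15 (1998), 309--322.

\bibitem{Bur} G.~A. Burnett, The high-frequency limit in general relativity, \emph{J. Math. Phys.} 30 (1989), 90--96.

\bibitem{CM} C. Clarkson and R. Maartens, Inhomogeneity and the foundations of concordance cosmology, \emph{Classical Quantum Gravity} 27 (2010), 124008.

\bibitem{EGS} J. Ehlers, P. Geren and R.~K. Sachs, Isotropic solutions of the Einstein--Liouville equations, \emph{J. Math. Phys.} 9 (1968), 1344--1349.

\bibitem{Ger} P. G\'erard, Microlocal defect measures, \emph{Comm. Partial Differential Equations} 16 (1991), 1761--1794.

\bibitem{Gia} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

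\bibitem{GW} S.~R. Green and R.~M. Wald, New framework for analyzing the effects of small scale inhomogeneities in cosmology, \emph{Phys. Rev. D} 83 (2011), 084020.

\bibitem{HL} C. Huneau and J. Luk, Trilinear compensated compactness and Burnett's conjecture in general relativity, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).

\bibitem{LNS} H. Lee, E. Nungesser and J. Stalker, On almost Ehlers--Geren--Sachs theorems, \emph{Classical Quantum Gravity} 39 (2022).

\bibitem{MSS} B. Meco, A. Sakovich and C. Sormani, Existence of uniform Temple charts and applications to null distance, arXiv:2509.11281.

\bibitem{NUWL} U.~S. Nilsson, C. Uggla, J. Wainwright and W.~C. Lim, An almost isotropic cosmic microwave temperature does not imply an almost isotropic universe, \emph{Astrophys. J.} 522 (1999), L1--L3.

\bibitem{Pet} P. Petersen, \emph{Riemannian geometry}, third edition, Springer, 2016.

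\bibitem{PWY} P. Petersen, G. Wei and R. Ye, Controlled geometry via smoothing, \emph{Comment. Math. Helv.} 74 (1999), 345--363.

\bibitem{Ras} S. R\"as\"anen, On the relation between the isotropy of the CMB and the geometry of the universe, \emph{Phys. Rev. D} 79 (2009), 123522.

\bibitem{SS24} A. Sakovich and C. Sormani, Introducing various notions of distances between space-times, arXiv:2410.16800.

\bibitem{Sor} C. Sormani, Friedmann cosmology and almost isotropy, \emph{Geom. Funct. Anal.} 14 (2004), 853--912.

\bibitem{SV} C. Sormani and C. Vega, Null distance on a spacetime, \emph{Classical Quantum Gravity} 33 (2016), 085001.

\bibitem{SW} C. Sormani and S. Wenger, The intrinsic flat distance between Riemannian manifolds and other integral current spaces, \emph{J. Differential Geom.} 87 (2011), 117--199.

\bibitem{SME} W.~R. Stoeger, R. Maartens and G.~F.~R. Ellis, Proving almost-homogeneity of the universe: an almost Ehlers--Geren--Sachs theorem, \emph{Astrophys. J.} 443 (1995), 1--5.

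\bibitem{Tar} L. Tartar, $H$-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990), 193--230.

\end{thebibliography}

\end{document}
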